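\documentclass[11pt]{article}
\usepackage[letterpaper,margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{hyperref}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{definition}[theorem]{Definition}
\newcommand{\eps}{\varepsilon}
\newcommand{\poly}{\operatorname{poly}}
\newcommand{\col}{\mathsf{col}}
\newcommand{\tok}{\mathsf{tok}}
\newcommand{\old}{\mathrm{old}}
\newcommand{\new}{\mathrm{new}}
\newcommand{\List}{\textsc{List}}
\renewcommand{\paragraph}[1]{\medskip\noindent{\bf #1}:}

\title{Dynamic Graph Coloring Against an Adaptive Adversary:\\ Worst-Case, Sequential, and Parallel}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We show how to maintain an explicit $(1+\eps)\Delta$-coloring of a fully dynamic graph at polylogarithmic \emph{worst-case} cost against an \emph{adaptive} adversary, even one that sees all past random bits. Here $\Delta$ bounds the maximum degree. One algorithm gives two results, both with high probability.
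\begin{itemize}
\item In the sequential setting, every update takes $\poly(\eps^{-1}\log n)$ time. Even for $O(\Delta)$ colors, the best previous worst-case bound against such an adversary was $\tilde O(\sqrt n)$, by Gil and Halld\'orsson [SODA'27]. Polylogarithmic time was known only with amortization, from Bhattacharya et al.\ [SODA'18].
\item In the parallel setting, every batch of $b$ updates takes $b\cdot\poly(\eps^{-1}\log n)$ work and $\poly(\eps^{-1}\log n)$ depth. The earlier batch-dynamic algorithms of Ghaffari and Koo and of Hutton and Melrod need an oblivious adversary.
\end{itemize}
The algorithm can use $\Delta+o(\Delta)$ colors at polylogarithmic cost. It does not reach $\Delta+1$ colors.
\end{abstract}

\section{Introduction}
A dynamic coloring algorithm is most useful when every single update is fast and when later updates may depend on the colors it has reported. For colorings with $O(\Delta)$ colors, each of these guarantees was available separately at polylogarithmic cost. We obtain them together:
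\begin{itemize}
\item[(A)] Sequentially, we maintain a $(\Delta+o(\Delta))$-coloring in polylogarithmic worst-case time against an adaptive adversary.
\item[(B)] In parallel, we achieve the same bound on the work per update, with polylogarithmic depth for a batch of any size.
\end{itemize}
Our main tool is a way to give each vertex a short list of colors that always contains many free ones, although the adversary sees the lists. The graph starts empty and has $n$ vertices. The adversary makes at most $\poly(n)$ updates, and it sees the entire past execution before choosing the next update or batch.

\subsection{Sequential Dynamic Coloring}
Against an oblivious adversary, $(\Delta+1)$-coloring is well understood. The $O(\log\Delta)$ amortized bound of Bhattacharya, Chakrabarty, Henzinger, and Nanongkai~\cite{BCHN} was lowered to $O(1)$ in~\cite{BGKLS,HP}. Ghaffari and Koo~\cite{GK} then obtained $O(1)$ expected time for each individual update. Through the reduction of~\cite{BFH}, they also obtained an implicit coloring with $O(\log^2 n)$ worst-case time with high probability. These algorithms rely on an inserted edge rarely being monochromatic. An adaptive adversary can keep inserting monochromatic edges.

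Against that adversary, the amortized time for $(\Delta+1)$-coloring went from $\tilde O(n^{8/9})$~\cite{BRW} to $\tilde O(n^{2/3})$~\cite{FH} and then to $\tilde O(\sqrt n)$~\cite{AY,GH}. The bound of Gil and Halld\'orsson~\cite{GH} is worst-case. Flin and Halld\'orsson~\cite{FH} identified $\sqrt n$ as the limit of testing a random color by scanning a neighborhood or a color class, and they noted that this limit applies even with $2\Delta$ colors. Haeupler and Paramonov~\cite{HaP} maintain $O(\Delta/\delta)$ colors in $\tilde O(n^{1/2+\delta})$ amortized time.

The closest earlier result is the deterministic $(1+o(1))\Delta$-coloring of~\cite[Theorem 4.1]{BCHN}. It has polylogarithmic update time, but only after amortization. To our knowledge, no worst-case bound below $\tilde O(\min\{\Delta,\sqrt n\})$ was known for $O(\Delta)$ colors against an adaptive adversary.

\paragraph{Our Sequential Result} We reduce this bound to a polylogarithm.

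\begin{theorem}[\textbf{Sequential Worst-Case Algorithm}]\label{thm:seq}
Let $\eps\in(0,1]$, and let $\Delta$ be a fixed bound on the maximum degree. There is a randomized algorithm that, with high probability, maintains an explicit $\lceil(1+\eps)\Delta\rceil$-coloring against an adaptive adversary and processes every edge insertion and deletion in $\poly(\eps^{-1}\log n)$ time. Initialization takes $n\cdot\poly(\eps^{-1}\log n)$ time.
\end{theorem}

\subsection{Parallel Batch-Dynamic Coloring}
We measure parallel algorithms by their work and depth. A batch is a set of edge insertions and deletions that arrive together. Ghaffari and Koo~\cite{GK} maintain a $(\Delta+1)$-coloring with $O(1)$ expected work per update and polylogarithmic depth. Hutton and Melrod~\cite{HM} do so with $O(\log\Delta)$ expected amortized work. Both assume an oblivious adversary.

\paragraph{Our Parallel Result} Theorem~\ref{thm:seq} is the case $b=1$ of the following theorem.

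\begin{theorem}[\textbf{Parallel Batch-Dynamic Algorithm}]\label{thm:par}
In the setting of Theorem~\ref{thm:seq}, the adaptive adversary may submit batches of arbitrary sizes. With high probability, every batch of $b$ updates is processed in $b\cdot\poly(\eps^{-1}\log n)$ work and $\poly(\eps^{-1}\log n)$ depth.
\end{theorem}

At a constant-factor cost in colors, the degree bound need not be known, and the guarantee becomes local.

\begin{corollary}\label{cor:local}
With the bounds of Theorem~\ref{thm:par} for constant $\eps$, and with no bound on the degrees, one can maintain an explicit coloring in which each vertex $v$ has a color in $\{1,\dots,8\max(1,\deg v)\}$.
\end{corollary}

\paragraph{What is not achieved} We do not obtain polylogarithmic worst-case time with exactly $\Delta+1$ colors, nor a deterministic algorithm. The degree of our polynomial is a large constant, which we have not optimized.

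\section{Method Overview}
This section is informal, and the proofs do not depend on it.

\subsection{Previous Methods}
\paragraph{A tree of colors} In~\cite{BCHN}, the colors are the leaves of a tree. Each vertex knows which neighbors have their colors below each ancestor of its own color. If an ancestor becomes too crowded, the vertex moves, at a cost proportional to the size of a slightly larger subtree. A potential function pays for these moves.

\paragraph{Short lists} Palette sparsification~\cite{ACK} gives each vertex a short random list of colors, so that only neighbors with intersecting lists matter. An adaptive adversary can see a list and block all of it with a few insertions.

\subsection{Cautionary Notes about the Previous Methods}
In the tree of colors, one move may make other vertices move, and the potential only limits the total number of moves over time. The adversary can build up potential slowly and release it at once. Random moves do not by themselves prevent this, because the adversary can force a vertex to move repeatedly until it lands where the adversary wants. Moreover, we can afford to lose only a factor of about $1+\eps/\log n$ per level of the tree.

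\subsection{Our Method}
\paragraph{Many tokens} We split the palette into $W=\poly(\eps^{-1}\log n)$ trees, and each vertex sends one token down each tree. The leaves that its tokens reach form its list. In a \emph{draw}, the tokens of a vertex descend one level, each to a random child. By selecting among polynomially many draws, the adversary controls only $O(\log n)$ bits per vertex. This is far less than the randomness in one draw.

\paragraph{Damage does not multiply} A draw is damaged when its tokens see more than their share of the neighbors' colors or tokens. Our main lemma says that $s$ units of activity damage far fewer than $s/P$ draws whose subtrees have $P$ colors. Redoing such a draw costs about $P$, so repair is faster than damage. We redo the most damaged draw of each level at a fixed rate. A backward argument, like the one for the cup game of Dietz and Sleator~\cite{DS}, then bounds the damage at all times.

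\paragraph{Keeping the colors spread out} The main lemma needs each token to have only a small influence. This would fail if many neighbors of a vertex took their colors in the same tree. We prevent it with the proactive resampling of~\cite{BBG,BSS}, which recolors a disturbed vertex again after delays $1,2,4,\dots$. Haeupler and Paramonov~\cite{HaP} showed that this rule needs care when the sampling distributions change over time. We therefore prove the bound that we need directly (Lemma~\ref{lem:proactive}).

\paragraph{Detecting damage} One recoloring affects too many draws for us to inform all of them. It triggers an audit of a few random ones instead.

\section{Preliminaries}
\paragraph{Parameters} Let $N=\poly(n)$ be an upper bound on $n$, $\Delta$, and the total number of updates. For a sufficiently large constant $C$, put
\[
\ell=\lceil\log_2N\rceil+1,\qquad \lambda=\lceil C\ell/\eps\rceil,\qquad k=\lambda^{20},\qquad L=\lambda^{27}.
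\]
If $\Delta<\lambda^{130}$, we uncolor one endpoint of each monochromatic edge and run the standard random color trials~\cite{Joh}. With high probability, these complete a $(\Delta+1)$-coloring in $O(\log N)$ rounds, and each round scans only the edges of uncolored vertices. This meets our bounds, so assume $\Delta\ge\lambda^{130}$.

Let $h\ge1$ be the largest integer with $k^h\lambda^{110}\le(1+\eps/2)\Delta$. Put
\[
W=\lfloor(1+\eps/2)\Delta/k^h\rfloor,\qquad P_i=k^{h-i}\ \ (0\le i\le h),\qquad P_{h+1}=1 .
\]
Then $\lambda^{110}\le W<\lambda^{130}$ and $h\le\ell\le\eps\lambda/C$. Also,
\begin{equation}\label{eq:slack}
\Delta\le(1-\eps/4)\,WP_0,\qquad WP_0+3h\le(1+\eps)\Delta .
\end{equation}

\paragraph{Search Trees} All sets are stored in balanced search trees with subtree sizes. They support batches of searches, insertions, deletions, and accesses by rank, with polylogarithmic work per element and polylogarithmic depth~\cite{PVW}.

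\paragraph{Concentrations} We use the bounds of Chernoff and Hoeffding. We also use Azuma's inequality: a sum of $m$ martingale differences, each bounded by $c$ in absolute value, exceeds $z$ in absolute value with probability at most $2e^{-z^2/(2mc^2)}$.

Finally, let $X_1,X_2,\dots$ be indicators, where $X_j$ has conditional probability $p_j$ given the past. Then $\exp\sum_{j\le m}(X_j-2p_j)$ is a supermartingale. By Ville's inequality, with probability at least $1-e^{-\lambda}$,
\begin{equation}\label{eq:ville}
\sum_{j\le m}X_j\le2\sum_{j\le m}p_j+\lambda\qquad\text{for all }m.
\end{equation}
Since $\lambda\ge C\log_2N$, we can take a union bound over $N^{O(1)}$ events of probability $e^{-\Omega(\lambda)}$. This is how all high-probability statements below are obtained.

\section{Definitions and Data Structures}
\paragraph{Tokens} The main colors are the leaves of $W$ complete $k$-ary trees of height $h$. A node of depth $i$ thus has $P_i$ colors below it. There are also $3h$ \emph{reserve} colors. We use the word ``node'' only for these trees.

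Each vertex has one \emph{token} in each tree, placed at some node. The vertex \emph{holds} that node and all its ancestors. A vertex is either uncolored or has as its color a leaf that it holds.

\paragraph{Loads} There are two types of load, $\mu\in\{\col,\tok\}$. For type $\col$, a vertex \emph{occupies} its color and all ancestors of its color. For type $\tok$, it occupies the nodes that it holds. For a set $S$ of vertices and a node $x$ of depth $i$, define
\[
\mu_S(x)=\frac{|\{v\in S: v\text{ occupies }x\}|}{U_i},\qquad\text{where } U_i=P_i\text{ for }\col\text{ and }U_i=WP_i\text{ for }\tok .
\]
Let $\bar\mu_S(x)$ be the average of $\mu_S$ over the children of $x$. Then $\bar\mu_S(x)\le\mu_S(x)$, and $\mu_S(y)\le k\mu_S(x)$ for each child $y$. One vertex occupies at most $U_i/P_i$ nodes of depth $i$. We write $N(u)$ for the current neighborhood of $u$.

\paragraph{Operations} The state of a vertex $u$ changes through three \emph{operations}.
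\begin{itemize}
\item $\textsc{Cut}(u,i)$, for $1\le i\le h+1$, uncolors $u$ and moves each token of depth at least $i$ up to its ancestor of depth $i-1$. It ends the draws of $u$ at levels $i,\dots,h$. A draw that has not ended is \emph{live}.
\item $\textsc{Draw}(u,i)$ applies when $u$ is uncolored and has live draws at exactly the levels $1,\dots,i-1$. Consider each token of depth $i-1$, say at node $x_t$ of tree $t$. If $\tok_{N(u)}(x_t)\le\lambda$, we estimate $\col_{N(u)}(x_t)$ within additive error $1$ by sampling. If this estimate is at most $\lambda-1$, the token is \emph{kept}. All other tokens of depth $i-1$ are \emph{dropped} and stay where they are. Each kept token then moves to an independent, uniformly random child $y_t$ of $x_t$.
\item A vertex with $h$ live draws may take a leaf that it holds as its color.
\end{itemize}
For a draw $d$, we write $K_d$ for the set of trees whose tokens were kept, and we use $x_t,y_t$ as above.

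The execution consists of \emph{rounds}. A round performs a set of cuts, a set of draws of one level, a set of color proposals, a batch of edge updates, or a step of the jobs defined below. A \emph{moment} is the end of a round.

\paragraph{Lists} For $0\le j\le h$, the set $\List(u,t,j)$ is meant to have an entry for each neighbor $v$ that holds the same depth-$j$ node of tree $t$ as $u$. For $j\ge1$, this entry is stamped with the round of the level-$j$ draw of $v$. An entry with an outdated stamp counts as wrong. To \emph{sync} a pair of vertices is to delete their wrong entries and insert their missing ones, in all lists of both. This takes $\lambda^{O(1)}$ time.

A few vertices are in the \emph{background}. We maintain the lists as follows.
\begin{itemize}
\item The endpoints of an updated edge are synced at once.
\item Just before and just after a cut or draw, the vertex is synced with every background vertex.
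\item A cut or draw of $u$ at level $i$ is \emph{repaired} by syncing $u$ with every vertex in its $W$ lists of depth $i-1$. Outside the background, this is done in the same round. In the background, the operation opens a \emph{job of level $i$}, which scans each of these lists in order of vertex name over several batches.
\end{itemize}
A background vertex has one open job. This job is either completed or replaced by a new job of the same or a smaller level.

\begin{lemma}\label{lem:lists}
At every moment, the entries of a pair are correct at depth $j$ unless one of the two vertices has an open job of level at most $j$.
\end{lemma}
\begin{proof}
A cut or draw at level $i$ affects only entries of depth at least $i$. Each such entry, whether stored or missing, comes with an entry of depth $i-1$ in the same tree. So a repair reaches every affected pair. In a round of simultaneous operations, apply this to the endpoint whose operation has the smaller level.

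Pairs of background vertices are synced after every change. Now let $u$ have a job of level $i$, and let $v$ be outside the background. A change to the tokens of $v$ or to the edge syncs the pair. Otherwise, an incorrect pair stays in a depth-$(i-1)$ list of $u$ until the scan reaches it. A replacement job of level $i'\le i$ also reaches it, through a list of depth $i'-1$.
\end{proof}

In particular, a vertex that starts a level-$i$ draw has correct lists of depth $i-1$. It reads the token loads from their sizes. It estimates the color loads with $\lambda^{O(1)}$ samples, since it samples only from lists of size at most $\lambda WP_{i-1}$. Hence, with high probability, a kept token has both loads at most $\lambda$, and a dropped token has a load above $\lambda/2$.

\paragraph{Scores} Fix a live level-$i$ draw $d$ of $u$. A neighbor $v$ is \emph{stable} if the edge $uv$ has been present ever since $d$ was made. A stable neighbor is \emph{old} if $i=1$ or if it has a live level-$(i-1)$ draw made before $d$. The other stable neighbors are \emph{new}.

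The draw has a counter $Z$, which starts at $0$. Each edge update at $u$ adds $1/(WP_i)$ to it. Each entry inserted into a depth-$(i-1)$ list of $u$ adds $1/(W^2P_{i-1})$. For each type $\mu$, define
\[
Y^\mu=\frac1W\sum_{t\in K_d}\Big(\mu_{\old}(y_t)-\bar\mu_{\old}(x_t)+\min\{\mu_{\new}(y_t),L\}\Big).
\]
The \emph{score} of $d$ is $\max\{\lambda^{11}Z,\ \lambda^3Y^{\col},\ \lambda^3Y^{\tok}\}$. Removing one neighbor from the stable set changes $Y^\mu$ by at most $1/(WP_i)$. One operation of a neighbor changes it by at most $2/(WP_i)$.

\begin{lemma}\label{lem:size}
If $d$ has $Z\le1$ and $t\in K_d$, then $|\List(u,t,i-1)|\le2W^2P_{i-1}$. If the live draws of $u$ at levels at most $j$ have $Z\le1$, and $u$ has no job of level at most $j$, then each depth-$j$ list of $u$ has at most $2kW^2P_j$ entries.
\end{lemma}
\begin{proof}
The first list had at most $\lambda WP_{i-1}$ entries when $d$ was made, and it has received at most $ZW^2P_{i-1}$ since. A list of depth $0$ has at most $\Delta\le WP_0$ entries. A list of depth $j\ge1$ is empty unless its token was kept at level $j$. In that case, its vertices also appear in the list of depth $j-1$.
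\end{proof}

\paragraph{Audits} We store $Z$ exactly. An \emph{audit} of $d$ estimates both values $Y^\mu$ within $\lambda^{-3}/4$, and it is skipped if $Z>1$. By Lemma~\ref{lem:lists}, every neighbor that occupies a child of $x_t$ is in $\List(u,t,i-1)$. Timestamps tell us whether that neighbor is old or new. So by Lemma~\ref{lem:size} and Hoeffding's bound, $\lambda^{O(1)}$ fresh samples from each of these lists suffice.

The \emph{estimate} of $d$ is its score computed from $Z$ and the last audited values. The draws of each level are kept sorted by estimate. At the end of each round, we audit the following draws.
\begin{itemize}
\item All draws made in the round, and all draws of the endpoints of updated edges.
\item For each operation of a vertex $v$, each level $i$ at which $v$ had a live draw before or after it, and each tree $t$, choose a random residue modulo $P_i$. Audit the level-$i$ draws of the vertices whose rank in $\List(v,t,i-1)$, before the operation, has this residue.
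\end{itemize}

\begin{lemma}\label{lem:audit}
With high probability, the following hold throughout.
\begin{enumerate}
\item The estimate of a live draw with $Z\le1$ is within $1/2$ of its score.
\item A draw starts with estimate at most $1$.
\item A level-$j$ draw causes at most $2\lambda W^2P_j$ insertions into lists of other vertices.
\end{enumerate}
\end{lemma}
\begin{proof}
Suppose an operation of $v$ changes its contribution to $Y^\mu$ of a level-$i$ draw $d$ of $u$. Then $v$ occupies a child of some $x_t$ before or after the operation. By Lemma~\ref{lem:lists}, $u$ is in $\List(v,t,i-1)$, so $d$ is audited with probability at least $1/P_i$. The chance that $\lambda P_i$ consecutive such operations cause no audit is at most $e^{-\lambda}$. Thus $Y^\mu$ drifts by at most $2\lambda/W$ between audits, which proves item 1.

For the other items, condition on everything up to the end of the round of $d$ except its own choices $y_t$ and what is computed from them. The values $\mu_{N(u)}(y_t)$ are then independent. They lie in $[0,k\lambda]$ and have means $\bar\mu_{N(u)}(x_t)\le\lambda$. By Hoeffding's bound, their sum is within $Wk\lambda\sqrt{\lambda/W}\le W\lambda^{-4}$ of its mean.

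At this moment $Z=0$, and every neighbor that occupies a child of $x_t$ is old. This gives item 2. The number of entries created by a level-$j$ draw is $WP_j\sum_t\tok_{N(u)}(y_t)$, which gives item 3.
\end{proof}

\section{The Batch-Dynamic Algorithm}
\subsection{Algorithm}
Initially, each vertex performs all $h$ draws and takes one of its leaves as its color.

We number the edge updates $1,2,\dots$ and call these numbers \emph{ticks}. In a batch of size $b$, level $i$ is \emph{fast} if $P_i\le b$ and \emph{slow} otherwise. Level $h$ is always fast. A \emph{request} $(v,i)$ asks that $v$ be cut at level $i$, drawn again, and recolored. Its \emph{weight} is $P_i$.

A batch is processed in phases. After each round, we raise an \emph{alarm} for every live draw whose estimate has grown by more than $2$ since the start of the phase, or since the draw was made if that is later. An alarm on a level-$i$ draw of $v$ creates the request $(v,i)$ for the next phase. The vertex $v$ makes no draws or proposals in the rest of a phase $p\ge1$ in which this happens.

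\paragraph{Phase $0$}
\begin{enumerate}
\item For each level $i\le h$, count the multiples of $P_i$ among the ticks of the batch. \emph{Pick} that many live level-$i$ draws with the largest estimates, or all of them if there are fewer. For each vertex $v$ with a picked draw, let $i$ be the smallest level of such a draw. If $i$ is fast, create the request $(v,i)$. If $i$ is slow, put $v$ in the background and perform $\textsc{Cut}(v,i)$ and $\textsc{Draw}(v,i)$.
\item Advance each open job by $3k^2W^2b$ entries in each of its lists, and add $b$ to its \emph{age}. If a job of $v$ at level $j$ now has age at least $P_j$, complete whatever remains of it. Then, if level $j+1$ is slow, perform $\textsc{Draw}(v,j+1)$, which opens a job of age $0$. Otherwise, \emph{release} $v$ from the background and create the request $(v,j+1)$.
\item Apply the edge updates. For each inserted monochromatic edge, create a request $(v,h+1)$ for one endpoint $v$.
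\item Create a request $(v,h+1)$ for each vertex $v$ that is \emph{due} at a tick of this batch, as defined below.
\end{enumerate}

\paragraph{Phase $p=1,2,\dots$} Take the requests created in the previous phase. Discard those of background vertices, and retain only the request of smallest level for each vertex. If none remain, the batch ends. Otherwise, let $\omega_p$ be their total weight, and do the following.
\begin{enumerate}
\item Perform $\textsc{Cut}(v,i)$ for all requests $(v,i)$.
\item For $j=1,\dots,h$, perform $\textsc{Draw}(v,j)$ for all requests $(v,i)$ with $i\le j$.
\item Repeat $\lambda^3$ times. Each requested vertex that is still uncolored chooses, with probability $1/(2\lambda)$, a uniformly random tree. If its token in that tree is at a leaf, it \emph{proposes} this leaf. It takes the leaf as its color if no neighbor has it or proposes it in this round.
\end{enumerate}
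The last test scans one list of depth $h$. It is correct by Lemma~\ref{lem:lists}, since background vertices are uncolored and do not propose.

\paragraph{End of the batch} Give the background vertices distinct reserve colors. These appear only in the output, and we continue to regard such vertices as uncolored.

A vertex is \emph{disturbed} in the batch if it received a request for any reason other than being due. Spread the disturbed vertices evenly over the ticks of the batch. A vertex assigned to tick $s$ becomes due at the ticks $s+2^j$, for $j\ge0$, that lie in later batches.

\medskip
The algorithm gives up if a batch needs a phase $p>\ell$. We will show that this is unlikely. The cap ensures that there are always $N^{O(1)}$ rounds.

Consider a vertex that is in the background at the end of a batch and was last sent there by a level-$i$ pick. Each of its jobs since then has age below $2P_j$, where $j$ is the level of the job. So that pick belongs to one of the last $3P_i$ ticks. Hence there are at most $3h$ background vertices at the end of a batch, and at most $4h$ at any time. Also, a vertex that remains in the background after phase $0$ has live draws only at slow levels.

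\subsection{Loads}
We first show that the adversary has little control over the trees in which colors are taken.

\begin{lemma}\label{lem:proactive}
Let $\Pi$ be a set of (vertex, tree) pairs that only grows and is determined at each moment by the past. With probability $1-Ne^{-\lambda}$, the following holds at every moment. At most $\lambda^5|\Pi|/W+\lambda$ vertices $v$ obtained their current color by a proposal in a tree $t$ such that $(v,t)$ was already in $\Pi$.
\end{lemma}
\begin{proof}
Fix a tick $T$, and consider the moments of the batch that begins just after $T$, if there is one. Call this batch \emph{critical} for every vertex. Call an earlier batch, with last tick $e$, critical for $v$ if at its start $v$ is not due at any tick in $(e,T]$. Whether a batch is critical is known when it starts. A vertex is uncolored during every batch in which it is due. Hence, at the moments considered, every color obtained by a proposal was obtained in a critical batch.

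Take four successive critical batches before the target batch in which $v$ is requested. Let their last ticks be $e_1<e_2<e_3<e_4\le T$. In the third, $v$ is disturbed or due. If it is due, the cause is a disturbance in the second batch or later, because the second batch is critical. Either way, $v$ was assigned to a tick $s\in(e_1,e_3]$.

Let $j$ be minimal with $s+2^j>e_4$, so that $2^j\le2(e_4-s)$. Since the fourth batch is critical, $s+2^j>T$. Thus $T-e_4<e_4-s<e_4-e_1$, which means $T-e_4<(T-e_1)/2$.

It follows that $v$ is requested in $O(\ell)$ critical batches. It takes part in at most $O(\ell^2\lambda^3)\le\lambda^5/2$ proposal rounds of these batches, and in each it chooses a given tree with probability at most $1/W$. Apply \eqref{eq:ville} to the events that, in such a round, $v$ chooses a tree $t$ with $(v,t)\in\Pi$. Their conditional probabilities sum to at most $\lambda^5|\Pi|/(2W)$. A union bound over $T$ finishes the proof.
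\end{proof}

\begin{lemma}\label{lem:loads}
With high probability, for every live draw $d$, every moment, and both types $\mu$:
\begin{enumerate}
\item $\mu_{\old}(x_t)\le\lambda^7$ for each $t\in K_d$. Hence $\mu_{\old}(y)\le L$ for each child $y$ of $x_t$.
\item $\frac1W\sum_{t\in K_d}\bar\mu_{\new}(x_t)\le\lambda^5Z+\lambda/W$.
\end{enumerate}
\end{lemma}
\begin{proof}
Let $d$ be a level-$i$ draw of $u$. Let $R_t$ be the set of neighbors that held $x_t$ when $d$ was made, so $|R_t|\le\lambda WP_{i-1}$. Every old neighbor that occupies $x_t$ lies in $R_t$. This proves item 1 for $\tok$.

For $\col$, at most $\lambda P_{i-1}$ members of $R_t$ have had a color below $x_t$ ever since $d$ was made. Apply Lemma~\ref{lem:proactive} to the set $\Pi$ that is empty before $d$ and equals $R_t\times\{t\}$ afterwards. At most $\lambda^6P_{i-1}+\lambda$ members have a color below $x_t$ that they obtained later. This proves item 1.

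For item 2, let $\Pi$ consist of the pairs $(v,t)$ such that an entry for $v$ has been inserted into $\List(u,t,i-1)$ since $d$ was made. Then $|\Pi|\le ZW^2P_{i-1}$. Suppose that a new neighbor $v$ occupies a child of $x_t$. Its level-$(i-1)$ draw came after $d$, and it was repaired before $v$ made its level-$i$ draw. That repair required an entry with a new stamp. So $(v,t)$ entered $\Pi$ before $v$ occupied the child, and before it proposed its current color, if it has one.

For $\tok$, the sum in item 2 is therefore at most $|\Pi|/(W^2P_{i-1})\le Z$. For $\col$, Lemma~\ref{lem:proactive} bounds it by $(\lambda^5|\Pi|/W+\lambda)/(WP_{i-1})$.
\end{proof}

\subsection{Free Colors}
Call a vertex \emph{healthy} if all its live draws have score at most $\lambda^2$. Call a leaf $y$ held by $u$ \emph{good} if $\col_{N(u)}(y)=0$ and $\tok_{N(u)}(y)\le\lambda$.

\begin{lemma}\label{lem:free}
Assume the conclusions of Lemma~\ref{lem:loads}, and that every draw so far was made by a healthy vertex. Then a healthy vertex $u$ with $h$ live draws holds at least $\eps W/6$ good leaves. In a proposal round in which it takes part, it is colored with probability at least $\lambda^{-2}$.
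\end{lemma}
\begin{proof}
For a healthy vertex $u$ with live draws up to level $i$, define
\[
A^\mu_i=\frac1W\sum_{y}\min\{\mu_{N(u)}(y),L\},
\]
where $y$ ranges over the depth-$i$ nodes held by $u$. By \eqref{eq:slack}, $A_0^\mu\le1-\eps/4$.

Consider the level-$i$ draw $d$ of $u$. At most $ZWP_i$ current neighbors are not stable, and they contribute at most $Z$ to $A_i^\mu$. Therefore
\[
A^\mu_i\le Z+Y^\mu+\frac1W\sum_{t\in K_d}\bar\mu_{\old}(x_t)\le Z+Y^\mu+A^\mu_{i-1}.
\]
The second step uses $\bar\mu_{\old}(x_t)\le\mu_{\old}(x_t)\le\min\{\mu_{N(u)}(x_t),L\}$, by Lemma~\ref{lem:loads}. Since $u$ is healthy, $Z+Y^\mu\le2/\lambda$. Hence $A_i^\mu\le1-\eps/4+2h/\lambda\le1-\eps/5$.

This bound also held at depth $i-1$ just before each level-$i$ draw. A dropped token has a load above $\lambda/2$, so each draw drops at most $4W/\lambda$ tokens. Thus $u$ holds at least $W-4hW/\lambda$ leaves. At most $(1-\eps/5)W$ of them are colors of neighbors, and at most $W/\lambda$ have token load above $\lambda$. This leaves at least $\eps W/6$ good leaves.

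The vertex proposes a good leaf with probability at least $\eps/(12\lambda)$. At most $\lambda W$ neighbors hold this leaf, and each proposes it with probability at most $1/(2\lambda W)$. So $u$ is colored with probability at least $\eps/(24\lambda)\ge\lambda^{-2}$.
\end{proof}

\subsection{Damage Does Not Multiply}
We begin with a statement about sampling. Fix a level, an integer $H\ge1$, and a set $\Omega$ of $N^{O(1)}$ \emph{points}. Suppose that each draw $d$ of this level has $N^{O(1)}$ \emph{tests}, indexed by a fixed set. A test consists of sets $Q_{t,y}\subseteq\Omega$, one for each $t\in K_d$ and each child $y$ of $x_t$. The tests may depend on the past, but they are determined before the children $y_t$ are chosen.

For $X\subseteq\Omega$, put $f_{t,y}=\min\{|Q_{t,y}\cap X|/H,\,1\}$. The \emph{discrepancy} of the test on $X$ is
\[
\delta(X)=\frac1W\sum_{t\in K_d}\Big(f_{t,y_t}-\frac1k\sum_{y}f_{t,y}\Big).
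\]

\begin{lemma}\label{lem:mix}
Let $\eta=\lambda^{-31}$. With high probability, for every $X\subseteq\Omega$ and every set $S$ of draws, with one test chosen for each,
\[
\Big|\sum_{d\in S}\delta_d(X)\Big|\le4\eta|S|+\frac{\lambda^2|X|}{\eta^3WH}.
\]
\end{lemma}

A direct union bound over $X$ would be too expensive. We first replace $X$ by a small sample, as in Maurey's empirical method.

\begin{proof}
Let $\rho=\min\{1,\lambda/(\eta^2H)\}$. For $X'\subseteq\Omega$, define $f'_{t,y}$ and $\delta'(X')$ as above, with $\rho H$ in place of $H$.

Identify a draw by its vertex and its round, and count a draw that does not occur as contributing $0$. Fix a nonempty $S$, the indices of its tests, and $X'$. Then $\sum_{d\in S}\delta'_d(X')$ is a sum of at most $|S|W$ martingale differences, each bounded by $1/W$. By Azuma's inequality,
\begin{equation}\label{eq:azuma}
\Big|\sum_{d\in S}\delta'_d(X')\Big|\le\sqrt{\frac{\lambda|S|(|S|+|X'|)}{W}}\le\eta|S|+\frac{\lambda(|S|+|X'|)}{4\eta W},
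\end{equation}
except with probability $2e^{-\lambda(|S|+|X'|)/2}$. There are $N^{O(|S|+|X'|)}$ choices of given sizes. So with high probability, \eqref{eq:azuma} holds for all choices.

Fix such an execution, and take any $S$, tests, and $X$. We claim that some $X'\subseteq X$ has $|X'|\le2\rho|X|$ and $|f'_{t,y}-f_{t,y}|\le\eta$ for all sets of the chosen tests. If $\rho=1$, take $X'=X$. Otherwise, include each point of $X$ independently with probability $\rho$.

If $|Q_{t,y}\cap X|\le H$, then by Chernoff's bound its sampled size deviates from its mean by more than $\eta\rho H$ with probability at most $2e^{-\lambda/3}$. If the set is larger, apply the same bound to a subset of size $H$. There are $N^{O(1)}$ sets, and the size bound fails with probability at most $1/2$ by Markov's inequality. So a suitable $X'$ exists.

Now $|\delta_d(X)-\delta'_d(X')|\le2\eta$ for each $d\in S$. The lemma follows from \eqref{eq:azuma}, since $W\ge\lambda/\eta^2$ and $|X'|\le2\lambda|X|/(\eta^2H)$.
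\end{proof}

\begin{definition}
Phase $0$ of a batch of $b$ updates has \emph{size} $b$, and phase $p\ge1$ has size $\omega_p$. A \emph{window} is a sequence of consecutive phases, possibly from several batches. Its size is the sum of their sizes. A draw \emph{jumps} in a window if it is live at two moments $\alpha<\beta$ of the window, its estimate at $\alpha$ is at most $\lambda^2-1$, and its estimate at $\beta$ is larger by more than $2$. The moment at which the window starts counts as one of its moments.
\end{definition}

\begin{lemma}\label{lem:window}
With high probability, for every level $i$ and every window of size $s$, at most $s/(\lambda^6P_i)$ level-$i$ draws jump in the window.
\end{lemma}
\begin{proof}
We use two counts. First, the window contains at most $s$ edge updates, and at most $\lambda s$ operations and updates in total. Indeed, phase $0$ has $O(h)$ operations, and a request causes at most $h+2$.

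Second, at most $\lambda(1+s/P_j)$ level-$j$ draws have a repair that overlaps the window. At most $s/P_j$ of them come from requests. At most $4h$ come from vertices that are in the background when the window starts. Each slow pick of level at most $j$ accounts for at most one more, and there are at most $h(1+s/P_j)$ such picks.

Let $d$ be a level-$i$ draw of $u$ that jumps between $\alpha$ and $\beta$. By Lemma~\ref{lem:audit}, its score is at most $\lambda^2$ at $\alpha$ and grows by more than $1$. This is also true if $Z>1$ at $\beta$. Thus one of the following holds:
\begin{itemize}
\item[(a)] $Z$ grows by at least $\lambda^{-11}$;
\item[(b)] $Z\le2\lambda^{-9}$ at $\beta$, and some $Y^\mu$ grows by at least $\lambda^{-3}$.
\end{itemize}
The counter $Z$ grows for only two reasons. An edge update at $u$ adds at most $2/(WP_i)$, including the entries that it inserts. The repair of a level-$(i-1)$ draw of a neighbor adds at most $1/(WP_{i-1})$.

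\paragraph{Small windows} Suppose $s\le P_{i-1}=kP_i$. By the two counts, each of $Z$, $Y^{\col}$, and $Y^{\tok}$ grows by $O(\lambda k/W)$. So no draw jumps. From now on, assume $s>P_{i-1}$.

\paragraph{Case (a)} By item 3 of Lemma~\ref{lem:audit}, one level-$(i-1)$ draw adds at most $2\lambda$ in total to the counters of all level-$i$ draws. Hence these counters grow in total by at most
\[
\frac{4s}{WP_i}+2\lambda\cdot\frac{2\lambda s}{P_{i-1}}\le\frac{5\lambda^2s}{kP_i}.
\]
So at most $5s/(\lambda^7P_i)$ draws satisfy (a).

\paragraph{Case (b)} Fix the type $\mu$, and write $U=U_i$. We apply Lemma~\ref{lem:mix} with $H=LU$.

A point is a tuple $(v,y,\pi,\tau_0,\tau_1)$, where $v$ is a vertex, $y$ is a node of depth $i$, and the other entries are round numbers or $\infty$. The point is \emph{actual} if $[\tau_0,\tau_1)$ is a maximal interval of moments during which $v$ occupies $y$, and $\pi$ is the round of the level-$(i-1)$ draw of $v$ that is live then. For $i=1$, we take $\pi=-\infty$. Let $X$ be the set of actual points that begin or end in a round of the window. An operation begins or ends at most $U/P_i$ of them, so
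\[
|X|\le\lambda sU/P_i .
\]

Let $d$ be made in round $r$, and let $N_d$ be the neighborhood of $u$ in that round. For each pair $\alpha<\beta$, the draw has three tests. In each, $Q_{t,y}$ consists of the points $(v,y,\pi,\tau_0,\tau_1)$ with $v\in N_d$ that satisfy, respectively,
\begin{enumerate}
\item $\pi<r$ and $\tau_0\le\alpha<\tau_1\le\beta$ \quad(old and leaving);
\item $\pi<r$ and $\alpha<\tau_0\le\beta<\tau_1$ \quad(old and arriving);
\item $\pi>r$ and $\alpha<\tau_0\le\beta<\tau_1$ \quad(new and arriving).
\end{enumerate}
These sets do not refer to which points are actual. They are therefore determined before the children $y_t$ are chosen.

Now let $d$ satisfy (b), and let $Z$ denote its counter at $\beta$. Let $N^*\subseteq N_d$ be its stable neighbors at $\beta$, so $|N_d\setminus N^*|\le ZWP_i$. For $a=1,2,3$, let $Ug^a_{t,y}$ be the number of points of $X$ that lie in the set $Q_{t,y}$ of test $a$ and have $v\in N^*$. Write $\bar g^a_t$ for the average of $g^a_{t,y}$ over $y$.

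Evaluating $Y^\mu$ at $\alpha$ with only the neighbors in $N^*$ changes it by at most $Z$. The function $\min\{\cdot,L\}$ is monotone and subadditive. Therefore
\[
Y^\mu(\beta)-Y^\mu(\alpha)\le Z+\frac1W\sum_{t\in K_d}\Big((g^2_{t,y_t}-\bar g^2_t)-(g^1_{t,y_t}-\bar g^1_t)+\min\{g^3_{t,y_t},L\}\Big).
\]
By item 1 of Lemma~\ref{lem:loads}, applied at $\alpha$ and at $\beta$, all $g^1_{t,y}$ and $g^2_{t,y}$ are at most $L$. So truncating them at $L$ has no effect. By item 2, subtracting the average over $y$ from the last term changes the right side by at most $\lambda^5Z+\lambda/W$.

After this subtraction, each of the three terms gives $L$ times a discrepancy, except that it is computed with $N^*$ in place of $N_d$. Restoring the vertices of $N_d\setminus N^*$ changes each term by at most $Z$. Writing $\delta^a$ for the discrepancy of test $a$ on $X$, we obtain
\[
\lambda^{-3}\le L\big(|\delta^1|+|\delta^2|+|\delta^3|\big)+(\lambda^5+4)Z+\lambda/W .
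\]
Since $Z\le2\lambda^{-9}$, some $|\delta^a|$ is at least $\lambda^{-3}/(4L)=\lambda^{-30}/4$.

Divide the draws that satisfy (b) into twelve classes according to $\mu$, $a$, and the sign of $\delta^a$. For each class $S$, Lemma~\ref{lem:mix} gives
\[
\frac{\lambda^{-30}}4|S|\le4\lambda^{-31}|S|+\frac{\lambda^{95}}{WLU}\cdot\frac{\lambda sU}{P_i}.
\]
Thus $|S|\le8\lambda^{99}s/(WP_i)\le8s/(\lambda^{11}P_i)$. Adding the twelve classes and case (a) proves the lemma.
\end{proof}

\subsection{Efficiency}
From now on, assume the conclusions of Lemmas~\ref{lem:audit}, \ref{lem:loads}, and \ref{lem:window}.

\begin{lemma}\label{lem:invariant}
Every batch, of $b$ updates, satisfies the following.
\begin{enumerate}
\item It ends by phase $\ell$, its phases have total size at most $\lambda^2b$, and it disturbs at most $\lambda b$ vertices.
\item No alarm is raised at a slow level. Every vertex is healthy when it draws or proposes.
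\item At its end, every live draw has estimate at most $\lambda^2/2$.
\end{enumerate}
\end{lemma}
\begin{proof}
We use induction on the batches. All estimates are at most $1$ after initialization.

\paragraph{Items 1 and 2} Put $\sigma=2(\ell+1)$. Until a draw has an alarm, its estimate grows by at most $2$ per phase, and so by at most $\sigma$ in the batch. By induction, it stays below $\lambda^2-1$. Hence its score is at most $\lambda^2$, and its first alarm is a jump within one phase.

By Lemma~\ref{lem:window}, a phase of size $s$ raises alarms on at most $s/(\lambda^6P_i)$ draws of level $i$. The resulting requests have total weight at most $hs/\lambda^6\le s/\lambda^5$.

We now bound $\omega_1$. The picks at each fast level have weight at most $2b$. Each of the at most $4h$ releases has weight at most $b$. Monochromatic edges contribute at most $b$, and so do the alarms of phase $0$. By induction, each earlier tick was assigned at most $\lambda$ vertices, so at most $\ell\lambda b$ vertices are due. Hence $\omega_1\le\lambda^2b/4$.

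Later requests come only from alarms, so $\omega_{p+1}\le\omega_p/\lambda^5$. This gives the bounds on the number of phases and on their total size. It also shows that at most $b$ draws have alarms. Thus at most $hb+4h+2b\le\lambda b$ vertices are disturbed.

At a slow level, $\lambda^2b/(\lambda^6P_i)<1$, so there is no alarm. A vertex that draws in the background, or remains there after phase $0$, has live draws only at slow levels. It is therefore healthy. Any other vertex draws or proposes only while none of its live draws has an alarm. This proves items 1 and 2. It also shows that every draw that was picked or had an alarm ends within the batch.

\paragraph{Item 3} Fix a level $i$. Call a batch \emph{active} if one of its ticks is a multiple of $P_i$. For an active batch $B$, let $\theta(B)$ be the maximum of $1$ and the estimates of the unpicked level-$i$ draws at the start of $B$. At the end of $B$, every level-$i$ estimate is at most $\theta(B)+\sigma$. If $\theta(B)>1$, then $B$ picks one draw for each multiple of $P_i$, and each picked draw has estimate at least $\theta(B)$.

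Let $B^*$ be the last active batch so far. The batches after it contain fewer than $P_i$ ticks, so they form a window of size at most $\lambda^2P_i$. No draw jumps in this window. Hence all estimates are now at most $\theta(B^*)+\sigma+2$. If there has been no active batch, the same argument bounds them by $3$.

It remains to bound $\theta(B^*)$. Put $\theta_j=1+j(\sigma+2)$. Consider the longest run of successive active batches that ends with $B^*$ and has $\theta(B)>\theta_j$ throughout. Let $m_j$ be the number of level-$i$ picks in this run.

Suppose $m_j\ge1$. Take the window that starts at the end of the active batch preceding the run, or at initialization, and ends with $B^*$. Its ticks include exactly $m_j$ multiples of $P_i$. So by item 1, its size is at most $\lambda^2(m_j+1)P_i$.

At the start of this window, all level-$i$ estimates are at most $\theta_j+\sigma$. Draws made later start with estimate at most $1$. The $m_{j+1}$ picks of the next run are distinct draws, and each had estimate above $\theta_{j+1}=\theta_j+\sigma+2$ when it was picked. So all of them jump in the window. By Lemma~\ref{lem:window},
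\[
m_{j+1}\le(m_j+1)/\lambda^4\le m_j/2 .
\]
Since $m_0\le N<2^\ell$, we get $m_\ell=0$, which means $\theta(B^*)\le\theta_\ell$. All estimates are therefore $O(\ell^2)$, which is at most $\lambda^2/2$.
\end{proof}

\begin{lemma}\label{lem:work}
Every batch of $b$ updates takes $\lambda^{O(1)}b$ work and $\lambda^{O(1)}$ depth.
\end{lemma}
\begin{proof}
A sync, an audit, and the choice of kept tokens each take $\lambda^{O(1)}$ time. It suffices to count the list entries that are scanned or selected for audits.

When a request $(v,i)$ is served, the draws of $v$ at levels below $i$ have no alarm. By Lemma~\ref{lem:size}, each list of depth $j\le i-1$ then has $\lambda^{O(1)}P_j$ entries. The vertices in a deeper list also appear in a list of depth $i-1$. So the cut, its repair, and its audits cost $\lambda^{O(1)}P_i$.

The draws and proposals that follow are made by a healthy vertex. By Lemma~\ref{lem:size}, a level-$j$ draw costs $\lambda^{O(1)}P_j$, and a proposal costs $\lambda^{O(1)}$. Hence phase $p\ge1$ takes $\lambda^{O(1)}\omega_p$ work.

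In phase $0$, the $O(h)$ background operations precede the edge updates. Until then, each counter has grown by only $O(h/W)$ in the batch, so all counters are below $1$. By Lemma~\ref{lem:size}, each of these operations triggers $\lambda^{O(1)}$ audits.

A job of level $j$ starts with at most $2kW^2P_{j-1}$ entries in each list. While it is open, at most $W^2P_{j-1}$ more are inserted, since its draw has $Z\le1$. So each scan meets at most $3k^2W^2P_j$ entries. It is therefore finished by the regular advances once the age of the job reaches $P_j$. All jobs together cost $\lambda^{O(1)}b$. The same bound holds for the picks, the updates, and the bookkeeping of due vertices.

Item 1 of Lemma~\ref{lem:invariant} now gives the work bound. A batch has $\lambda^{O(1)}$ rounds. Within a round, the syncs, audits, and proposals are carried out in parallel. We remove duplicates and group the changes by search tree using parallel sorting. Each round thus has depth $\lambda^{O(1)}$.
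\end{proof}

\subsection{Proofs of the Main Results}
\begin{proof}[Proof of Theorems~\ref{thm:seq} and \ref{thm:par}]
By Lemmas~\ref{lem:free} and \ref{lem:invariant}, a vertex that takes part in a proposal round is colored with probability at least $\lambda^{-2}$. So with high probability, in every phase, each requested vertex is either colored or has an alarm. In the latter case, it is requested again in the next phase. Hence, at the end of a batch, only background vertices are uncolored.

Phase $1$ uncolors an endpoint of every monochromatic edge, and a successful proposal never creates one. The at most $3h$ background vertices receive distinct reserve colors. The output is therefore a proper coloring of all vertices. By \eqref{eq:slack}, it uses at most $(1+\eps)\Delta$ colors.

Lemma~\ref{lem:work} gives the work and depth, and $\lambda=O(\eps^{-1}\log n)$. Initialization takes $\lambda^{O(1)}$ time per vertex. Every probability bound above was taken conditionally on the past, so the adversary may see all of it. Taking $b=1$ gives Theorem~\ref{thm:seq}.
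\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:local}]
Each vertex $v$ numbers its edges $1,\dots,\deg v$. After a batch, it appends the inserted edges and fills the gaps with its last edges. This changes $O(b)$ numbers in total.

For $0\le j\le\lceil\log_2n\rceil$, let $G_j$ consist of the edges whose number is at most $2^j$ at both endpoints. Then $G_j$ has maximum degree at most $2^j$, and it receives $O(b)$ updates. Run Theorem~\ref{thm:par} on each $G_j$ with $\eps=1$, using the colors $2^{j+1}-1,\dots,2^{j+2}-2$. These palettes are disjoint.

Vertex $v$ outputs its color in $G_j$ for the least $j$ with $2^j\ge\deg v$. If two adjacent vertices use the same $j$, then their edge lies in $G_j$, so the coloring is proper. The color of $v$ is less than $2^{j+2}\le8\max(1,\deg v)$.
\end{proof}

\end{document}
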